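\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\EM}{\mathsf{EM}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\E}{\mathbf E}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\score}{score}

\title{Mean Estimation in Every Norm with Pure Differential Privacy\\ via an Iterated Exponential Mechanism}
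\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time, pure differentially private algorithm that estimates the mean of a $d$-variate distribution with bounded covariance, with error measured in an \emph{arbitrary} norm. Earlier algorithms, designed for Euclidean error, use about $d/(\alpha^2\e)$ samples to reach error $\alpha$ with privacy $\e$. Up to logarithmic factors, we replace $d$ in this term by the squared Gaussian width of the norm. For the maximum error over all coordinates, that quantity is $O(\log d)$.

Besides the usual cost of locating the mean in a ball, the algorithm uses $O(d/\alpha^2)$ further samples, a number that does not depend on $\e$. We remove this term when running time is unrestricted, and we prove that efficient robust algorithms with oracle access to the norm need it. The other terms match information-theoretic lower bounds up to logarithmic factors. The algorithm tolerates any fixed fraction of corruptions below $1/2$. For Euclidean error we also obtain the optimal rate for distributions that have only $p$ moments, $1<p<2$.

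The main technique is a reduction from private to robust estimation that compares Gaussian measures where earlier reductions compare volumes.
\end{abstract}

\tableofcontents

\section{Introduction}

How well can one estimate the mean $\mu$ of a distribution on $\R^d$ with covariance at most $I$, without exposing any single sample? For Euclidean error the answer is well understood. Given that $|\mu|\le R$, Hopkins, Kamath and Majid \cite{HKM22} obtain error $\alpha$ with probability $1-\beta$, in polynomial time and under pure differential privacy, from
\begin{equation}\label{eq:hkm}
\tilde O\left(\frac{d+\log(1/\beta)}{\alpha^2\e}+\frac{d\log R+\min(d,\log R)\log(1/\beta)}{\e}\right)
\end{equation}
samples. The leading term $d/(\alpha^2\e)$ is necessary.

Often a different guarantee is wanted. A table of $d$ statistics should be accurate in every entry, and a matrix should be accurate in operator norm. Without privacy, $O(\log d/\alpha^2)$ samples give error $\alpha$ in every coordinate. With pure privacy, estimating the coordinates one at a time divides the budget by $d$, while a Euclidean guarantee allows all of the error to fall in one coordinate. Both routes lead back to $d/(\alpha^2\e)$. We therefore ask:
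\begin{center}
\emph{In a general norm, must the cost of pure privacy be $d/(\alpha^2\e)$?\\ If not, can the true cost be attained in polynomial time?}
\end{center}
We determine this cost in every norm, up to logarithmic factors, and attain it efficiently.

\begin{definition}[Pure differential privacy \cite{DMNS06}]
A randomized algorithm $\mathcal A$ is $\e$-DP if $\Pr(\mathcal A(X)\in F)\le e^\e\Pr(\mathcal A(X')\in F)$ for all events $F$ and all datasets $X,X'$ of size $n$ that differ in one point.
\end{definition}

Write $|\cdot|$ for the Euclidean norm. Let $\|\cdot\|$ be any norm on $\R^d$, scaled so that $\max_{|x|=1}\|x\|=1$ and given by an evaluation oracle. Put
\[
w=\E_{G\sim\mathcal N(0,I)}\|G\|\in[\sqrt{2/\pi},\sqrt d],\qquad \Lambda=\log(ed/w^2).
\]
We call $w$ the \emph{Gaussian width} of the norm.

\begin{theorem}[Main Theorem]\label{thm:main}
Fix $\eta_0<1/2$. For every norm as above, $R\ge1$, $\alpha,\e\in(0,1]$ and $\beta\in(0,1/2]$, there is a polynomial-time $\e$-DP algorithm with the following guarantee. Let $\cD$ have mean $\mu$ with $|\mu|\le R$ and covariance at most $I$. Given $n$ samples from $\cD$, of which an unknown fraction $\eta\le\eta_0$ has been replaced by an adversary, the algorithm outputs $\hat\mu$ with $\|\hat\mu-\mu\|\le\alpha+C\sqrt\eta$ with probability at least $1-\beta$, provided that
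\begin{equation}\label{eq:main}
n\ge C\left(\frac{w^2\Lambda^3+\log(1/\beta)}{\alpha^2\e}+\frac{d\log(2R)}{\e}+\frac d{\alpha^2}\right).
\end{equation}
Here $C$ depends only on $\eta_0$. If the algorithm is also given a matrix $Q\succeq0$ with $\|x\|^2\le x^\top Qx$ for all $x$, the last term may be replaced by $\Lambda^2\Tr Q/\alpha^2$. If running time is unrestricted, the last term may be deleted.
\end{theorem}

For the Euclidean norm $w^2\Lambda^3=O(d)$, so \eqref{eq:main} gives \eqref{eq:hkm} with no hidden logarithms and without the factor $\min(d,\log R)$. For the operator norm on $\sqrt d\times\sqrt d$ matrices, $w^2=O(\sqrt d)$. For $\ell_\infty$, $w^2\Lambda^3=O(\log^4(2d))$. Thus, once the mean has been roughly located, privacy costs about as much for all $d$ coordinates as for one.

\paragraph{What is optimal, and what remains}
The strongest statement one could hope for is \eqref{eq:main} in polynomial time, with no last term and no factor $\Lambda^3$. We prove that this statement is false in the oracle model. An algorithm with error $\alpha+O(\sqrt\eta)$ and $n\ge d$ needs either $\Omega(d/\alpha^2)$ samples or $e^{\Omega(w^2)}$ evaluations of the norm, even if it is not private (Theorem~\ref{thm:oracle}). The obstruction comes from heavy tails. If the \emph{empirical} covariance is bounded, the empirical mean can be released in polynomial time without the last term (Corollary~\ref{cor:emp}).

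The first two terms of \eqref{eq:main} are necessary in every norm once $R$ is large enough, with $w^2/\Lambda^2$ in place of $w^2\Lambda^3$ (Theorem~\ref{thm:lb}). We do not determine the right power of $\Lambda$. We also do not determine the best polynomial-time bound for explicit norms such as $\ell_\infty$, where the last term can be reduced (Corollary~\ref{cor:linf}).

\paragraph{Dropping the variance}
The first phase of the algorithm does not need a finite covariance. Suppose that $\E|\ip{v,X-\mu}|^p\le1$ for all unit vectors $v$ and some $p\in(1,2]$. Then this phase reaches Euclidean error $\alpha+O(\eta^{1-1/p})$ in polynomial time from
\[
O_p\left(\frac{d+\log(1/\beta)}{\alpha^{p/(p-1)}\e}+\frac{d\log(2R)}\e\right)
\]
samples (Theorem~\ref{thm:coarse}). This sample size is optimal up to a constant factor (Theorem~\ref{thm:lb}).

\subsection{Related Work}

\begin{table}[t]
\centering
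\begin{tabular}{@{}llll@{}}
\toprule
Result & General norm & $\ell_\infty$ & Poly time\\ \midrule
\cite{KSU20} & $d/\e$ & $d/\e$ & No\\
\cite{HKM22,HKMN23} & $d/\e$ & $d/\e$ & Yes\\
Theorem~\ref{thm:main}, Corollary~\ref{cor:linf} & $w^2/\e+d$ & $1/\e+\sqrt{d/\e}$ & Yes\\
Theorem~\ref{thm:main} & $w^2/\e$ & $1/\e$ & No\\ \midrule
Lower bound (Theorem~\ref{thm:lb}) & $w^2/\e$ & $1/\e$ & \\ \bottomrule
\end{tabular}
\caption{Sample complexity under pure DP and bounded covariance, multiplied by $\alpha^2$. Logarithmic factors and the term $d\log R/\e$ are omitted. The first two rows come from Euclidean guarantees and $\|x\|\le|x|$.}
\label{tab}
\end{table}

Private mean estimation under moment bounds was studied in \cite{BD14,KSU20} and made efficient under pure DP in \cite{HKM22}; see Table~\ref{tab}. The closest later work is that of Hopkins, Kamath, Majid and Narayanan \cite{HKMN23}. They give a general reduction from private to robust estimation, found independently in \cite{AUZ23} and related to the inverse sensitivity mechanism \cite{AD20}, and they use it to sharpen \eqref{eq:hkm} slightly. Our score function, our first phase and our sampler follow their method. We make no claim of novelty for the Euclidean case with $p=2$.

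Chen, Sridharan and Steurer \cite{CSS26} use linear sketches to obtain efficient pure DP algorithms whose privacy cost depends on the intrinsic dimension of a sparse or low-rank \emph{parameter}. In our problem the mean has no structure, and the saving comes from the loss. Anisotropic sub-Gaussian distributions under approximate DP are treated in \cite{DJYZZ24,GLSUZ26}. Gaussian base measures for the exponential mechanism appear in \cite{AKRS19}. Private refinement of an earlier estimate appears in \cite{BDKU20,HKM22} and, for the $\ell_\infty$ error of counting queries, in \cite{SU16}.

Without privacy, estimation in general norms was studied by Lugosi and Mendelson \cite{LM19}, and algorithmically in \cite{CHKRT20}. Bartl and Mendelson \cite{BM25} reach the Gaussian width by combining generic chaining with one-dimensional estimators; Lemma~\ref{lem:chain} adapts their idea. The non-private rate without a variance is due to \cite{CTBJ22}. Our semidefinite program is a small fragment of the sum-of-squares programs for robust estimation \cite{HL18,KSS18}. The rounding and minimax argument in Lemma~\ref{lem:weights} follows \cite{DL22,HLZ20}.

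\section{Techniques}

\subsection{The Iterated Exponential Mechanism}

Let $B$ and $K$ be the unit balls of $|\cdot|$ and $\|\cdot\|$. Suppose that $\cC_k$ is a set of means that are plausible after changing $k$ samples. Under bounded covariance we can hope that $\mu\in\cC_0$ and that, apart from sampling error, $\cC_k\subseteq\mu+O(\sqrt{k/n})B$. Give a point $\theta$ the score $\min\{k:\theta\in\cC_k+aK\}$ and run the exponential mechanism \cite{MT07}.

\paragraph{Why volumes cost a factor $d$}
With Lebesgue measure as the base measure, the analysis compares the volume of $\cC_k+aK$ with that of $aK$. Enlarging a body by a constant factor multiplies its volume by $e^{\Theta(d)}$. So the analysis only bounds the score by about $d/\e$, and the error by $\sqrt{d/(\e n)}$, in a direction that it does not control.

\paragraph{Gaussian measure gives a contraction}
Suppose we already have a point $c$ with $\mu-c\in aK+rB$. Use $\mathcal N(c,\sigma^2I)$ as the base measure, and enlarge $a$ to $a'=a+2\sigma w$. The set $2\sigma wK$ has measure at least $1/2$ under $\mathcal N(0,\sigma^2I)$. Shifting a symmetric set by a vector of length $r$ reduces its measure by a factor of at most $e^{r^2/(2\sigma^2)}$, whatever the dimension. So the points of score zero have measure $e^{-O(1+r^2/\sigma^2)}$, and the output $c'$ has score about $r^2/(\sigma^2\e)$. This means that
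\[
\mu-c'\in a'K+O\Big(\frac r{\sigma\sqrt{\e n}}\Big)B.
\]
When $\sigma$ is a large multiple of $1/\sqrt{\e n}$, one round halves the Euclidean part of the error and adds only $O(w/\sqrt{\e n})$ to the other part. It is essential to track the two parts separately, since the Euclidean length of the total error need not decrease.

\subsection{Private Mean Estimation}

A coarse phase with Lebesgue measure gives $r\approx\sqrt{d/(\e n)}$. Then $O(\Lambda)$ rounds of contraction reduce $r$ to $w/\sqrt{\e n}$. Errors add over the rounds and the rounds share the privacy budget, which explains the factor $\Lambda^3$. Giving more of the budget to the last rounds keeps this factor away from $\log(1/\beta)$.

It remains to construct the sets $\cC_k$. We impose median-of-means constraints at all dyadic bucket sizes at once. A semidefinite relaxation gives convex sets with Euclidean sampling error $\sqrt{d/n}$, which is the source of the last term in \eqref{eq:main}. Testing only the directions of a generic chaining reduces the sampling error to $w/\sqrt n$ in the given norm, at the expense of efficiency. Finally, we replace the Gaussian by a projection of the uniform measure on an $n$-dimensional ball. Then the only sampling tool we need is uniform sampling from convex bodies.

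\section{Preliminaries}

Let $K^\circ$ be the dual unit ball, so that $K^\circ\subseteq B\subseteq K$. Let $N(F,L)$ be the least number of translates of $L$ that cover $F$. Throughout,
\[
\ell=\log(e/\beta),\qquad \delta=(1-2\eta_0)/5\in(0,1/5],
\]
and $C$ denotes a constant that depends only on $\eta_0$ and may change from line to line. An \emph{$\eta$-corruption} of $X\in(\R^d)^n$ is a dataset that differs from $X$ in at most $\eta n$ positions. We always assume $\eta\le\eta_0$.

Running time is measured in terms of $n$, $d$ and the bit length of the input, and an evaluation of the norm counts as one step. The algorithms take $w$ as an input, and any upper bound in $[w,\sqrt d]$ may be used in its place. Parameters that do not depend on the data are rounded to rationals, which affects only constants.

We use two standard properties of privacy. Privacy parameters add under adaptive composition. Changing $k$ inputs of an $\e$-DP algorithm changes probabilities by a factor of at most $e^{k\e}$ (group privacy). We also use the following results.

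\begin{fact}[Vapnik--Chervonenkis; see \cite{Ver18}]\label{fact:vc}
For $m$ i.i.d.\ points in $\R^{d'}$, with probability at least $1-e^{-u}$ the empirical and true measures of every halfspace differ by $O(\sqrt{(d'+u)/m})$.
\end{fact}

\begin{fact}[\cite{vBE65}]\label{fact:vbe}
If $\xi_i$ are independent and centered and $1\le p\le2$, then $\E|\sum_i\xi_i|^p\le2\sum_i\E|\xi_i|^p$.
\end{fact}

\begin{fact}[Majorizing measures and Dudley's bound; see \cite{Tal21}]\label{fact:chain}
There are sets $\cT_j\subseteq K^\circ$ with $|\cT_j|\le2^{2^j}$ and maps $\pi_j:K^\circ\to\cT_j$ such that $\sum_{j\ge0}2^{j/2}|v-\pi_jv|=O(w)$ for all $v\in K^\circ$. Also, for an absolute constant $C_D\ge1$ and all $t_0\in(0,1]$,
\[
w\le C_D\Big(t_0\sqrt d+\int_{t_0}^1\sqrt{\log N(K^\circ,tB)}\,dt\Big).
\]
\end{fact}

\begin{fact}[\cite{GLS88,DFK91}; see \cite{HKMN23} for finite precision]\label{fact:convex}
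Let $F$ be a convex body, given with a ball inside it and a ball around it. Weak membership in $F$ and weak linear optimization over $F$ are polynomial-time equivalent. Given either, the following can be done in time polynomial in the dimension, the input length, $1/\gamma$, $\log(1/\xi)$ and $\log(1/\delta')$:
\begin{enumerate}
\item minimize an efficiently computable convex function over $F$ to within $\xi$;
\item estimate $\vol(F)$ to within a factor $e^{\pm\gamma}$, with failure probability $\delta'$;
\item sample, to within total variation distance $\delta'$, the cell of a grid of mesh $\xi$ that contains a uniform point of $F$.
\end{enumerate}
\end{fact}

\section{Meta-Theorem on the Iterated Exponential Mechanism}

\paragraph{Setup}
The meta-theorem uses the data only through a family of sets.

\begin{definition}
A family of closed sets $\cC_k(X)\subseteq\R^d$, indexed by integers $k\ge0$ and datasets $X\in(\R^d)^n$, is \emph{stable} if $\cC_k(X)\subseteq\cC_{k+1}(X')$ whenever $X$ and $X'$ differ in at most one point. A dataset $X$ is \emph{$(A,k_0,\rho)$-good for $\mu$} if $\mu\in\cC_0(X)$ and
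\[
\cC_k(X)\subseteq\mu+\rho K+A\sqrt{(k+k_0)/n}\;B\qquad\text{for all }k\le(1-3\delta)n.
\]
\end{definition}

Fix a stable family, a probability measure $\nu$ on $\R^d$ and a convex body $L$. For a dataset $Y$, let $\score_Y(\theta)$ be the least $k<n$ with $\theta\in\cC_k(Y)+L$, or $n$ if there is none. The mechanism $\EM(\nu,L,\e)$ samples $\theta$ with density proportional to $e^{-\e\score_Y(\theta)/6}$ with respect to $\nu$. By stability the score has sensitivity $1$, so $\EM$ is $(\e/3)$-DP. If $\mu\in\cC_h(Y)$, the score is at most $h$ on $\mu+L$. Hence, for every set $F$ on which the score exceeds $h+j$,
\begin{equation}\label{eq:em}
\Pr(\EM\in F)\le e^{-\e j/6}\,\frac{\nu(F)}{\nu(\mu+L)}.
\end{equation}
An \emph{implementation with precision $\xi$} is an $\e$-DP algorithm whose output $\hat\theta$ satisfies
\begin{equation}\label{eq:impl}
\Pr(\hat\theta\notin F+\xi B)\le2\Pr(\EM\notin F)+e^{-n}\qquad\text{for all }Y\text{ and all closed }F.
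\end{equation}
If running time is ignored, $\EM$ is an implementation of itself.

\begin{theorem}[Meta-Theorem]\label{thm:meta}
Fix a stable family, numbers $A\ge1$, $\rho\ge0$ and $0\le k_0\le n$, and an integer $T\ge1$. Suppose $n\ge\max(d,\,CT(T+\ell)/\e)$. The algorithm below is $\e$-DP. If $X$ is $(A,k_0,\rho)$-good for $\mu$, the input $Y$ is an $\eta$-corruption of $X$, and $|c_0-\mu|\le A$, then with probability at least $1-\beta$,
\[
\|c_T-\mu\|\le T\rho+2^{-T}|c_0-\mu|+CA\left(\sqrt{\frac{T^3w^2+\ell}{\e n}}+\sqrt{\frac{k_0}n}+\sqrt\eta\right).
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:meta}}

Let $\Pi$ keep the first $d$ coordinates of a vector. Let $U=\Pi V$, where $V$ is uniform in the Euclidean ball of radius $\sqrt n$ in $\R^n$.

\paragraph{IteratedExponentialMechanism} Input: a dataset $Y$ and a point $c_0$. Set $a_0=0$. For $t=1,\dots,T$:
\begin{enumerate}
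\item Let $\e_t=\frac\e3\big(\frac1T+2^{t-T}\big)$ and $\sigma_t^2=12A^2/(\delta\e_tn)$.
\item Let $\nu_t$ be the law of $c_{t-1}+\sigma_tU$, and let $L_t=(a_{t-1}+2\sigma_tw)K$.
\item Draw $c_t$ from an implementation of $\EM(\nu_t,L_t,\e_t)$ with precision $\sigma_tw$.
\item Let $a_t=a_{t-1}+3\sigma_tw+\rho$.
\end{enumerate}
Output $c_T$.

\medskip
The next lemma is an analogue of the Gaussian shift inequality that is used to prove the dual Sudakov inequality \cite[Section 3.3]{LT91}.

\begin{lemma}[Shifted balls]\label{lem:shift}
If $x\in\R^d$ and $|x|^2\le n/2$, then $\Pr(U\in x+2wK)\ge\frac14e^{-|x|^2}$.
\end{lemma}
\begin{proof}
Let $G_n$ be a standard Gaussian vector in $\R^n$. Both $V$ and $G_n$ have a uniform direction that is independent of their length. Moreover $\E|V|=n^{3/2}/(n+1)\le n/\sqrt{n+1}\le\E|G_n|$. So $\E\|U\|\le w$. By Markov's inequality, the symmetric set $F=\{y:|y|\le\sqrt n,\ \|\Pi y\|\le2w\}$ has at least half the volume of the ball.

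Regard $x$ as a vector in $\R^n$ and let $\gamma=\sqrt{1-|x|^2/n}$. The points $y\in\gamma F$ with $\ip{x,y}\le0$ make up at least half of $\gamma F$. Each of them satisfies $|x+y|^2\le|x|^2+\gamma^2n=n$ and $\Pi(x+y)\in x+2wK$. The probability is therefore at least $\gamma^n/4$. This is at least $\frac14e^{-|x|^2}$, because $1-u\ge e^{-2u}$ on $[0,1/2]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:meta}]
Privacy follows from $\sum_t\e_t\le\e$.

Let $h\le\eta n$ be the number of positions where $X$ and $Y$ differ. Then $2h\le(1-5\delta)n$. Stability gives $\mu\in\cC_h(Y)$ and $\cC_k(Y)\subseteq\cC_{k+h}(X)$. Put $\beta_t=2^{t-T-1}\beta$ and $r_0=|c_0-\mu|$, and define
\[
j_t=\frac6{\e_t}\Big(\frac{r_{t-1}^2}{\sigma_t^2}+\log\frac{16}{\beta_t}\Big)=\frac{\delta nr_{t-1}^2}{2A^2}+\frac6{\e_t}\log\frac{16}{\beta_t},\qquad r_t^2=\frac{A^2(k_0+2h+j_t)}n.
\]
Since $\e_t\ge\e/(3T)$, the assumption on $n$ makes the last term of $j_t$ at most $\delta n$. If $r_{t-1}^2\le2A^2$, then $j_t\le2\delta n$, so $2h+j_t\le(1-3\delta)n$ and $r_t^2\le2A^2$. By induction these bounds hold for all $t$. In particular $r_{t-1}^2/\sigma_t^2\le n/2$.

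We claim that the invariant
\[
\mu-c_t\in a_tK+r_tB,
\]
which holds at $t=0$, survives round $t$ except with probability $\beta_t$. Write $\mu-c_{t-1}=y+x$ with $\|y\|\le a_{t-1}$ and $|x|\le r_{t-1}$. If $\sigma_tU\in x+2\sigma_twK$, then $c_{t-1}+\sigma_tU\in\mu+L_t$. So Lemma~\ref{lem:shift} gives $\nu_t(\mu+L_t)\ge\frac14e^{-r_{t-1}^2/\sigma_t^2}$. By \eqref{eq:em}, the score of $\EM$ exceeds $h+j_t$ with probability at most $\beta_t/4$. Every point with score at most $h+j_t<n$ lies in
\[
\cC_{\lfloor2h+j_t\rfloor}(X)+L_t\subseteq\mu+(\rho+a_{t-1}+2\sigma_tw)K+r_tB.
\]
The claim now follows from \eqref{eq:impl}, since $B\subseteq K$ and $e^{-n}\le\beta_t/2$.

As $\sum_t\beta_t\le\beta$, we have $\|c_T-\mu\|\le a_T+r_T$ with probability at least $1-\beta$. The bound $\e_t\ge\e/(3T)$ gives $a_T\le T\rho+CAT^{3/2}w/\sqrt{\e n}$. The bound $\e_t\ge2^{t-T}\e/3$ gives
\[
r_t^2\le\frac{r_{t-1}^2}4+\frac{A^2(k_0+2h)}n+CA^2\,\frac{2^{T-t}(\ell+T-t)}{\e n}.
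\]
Unroll this recursion. Since $\sum_{i\ge0}4^{-i}2^i(\ell+i)=O(\ell)$, we get
\[
r_T^2\le4^{-T}r_0^2+CA^2\Big(\frac{k_0}n+\eta+\frac\ell{\e n}\Big).\qedhere
\]
\end{proof}

\section{Coarse Estimation}

In this section we construct a stable family for which $\EM$ can be implemented efficiently, and we use it to find the starting point $c_0$. Let $p\in(1,2]$ and $q=p/(p-1)$. Assume that the mean $\mu$ of $\cD$ satisfies $|\mu|\le R$ and that
\begin{equation}\label{eq:moment}
\E_{x\sim\cD}|\ip{v,x-\mu}|^p\le1\qquad\text{whenever }|v|=1.
\end{equation}
For $p=2$ this says that the covariance is at most $I$.

\begin{theorem}[Euclidean estimation]\label{thm:coarse}
Let $n\ge C(d\log(2R)+\ell)/\e$. There is a polynomial-time $\e$-DP algorithm which, given an $\eta$-corruption of $n$ samples from $\cD$, outputs $c_0$ such that with probability at least $1-\beta$,
\[
|c_0-\mu|\le C\Big(\frac{d+\ell}{\e n}+\eta\Big)^{1/q}.
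\]
\end{theorem}

\subsection{The Semidefinite Program}

Let $\zeta=1/(n(3+R^2))$, and let $\Xi\ge1+R^2$ be a number of polynomial bit length, to be fixed in Appendix~\ref{app}. These two parameters matter only for numerical computation.

\begin{definition}\label{def:sdp}
Let $y_1,\dots,y_m\in\R^{d'}$ and $t\ge1/n$, and let $E_i$ be the $d'\times(d'+1)$ matrix $(y_i\ \ {-I})$. Define $\cQ_k(y,t)$ to be the set of $x\in\R^{d'}$ for which there are symmetric matrices $M,M_1,\dots,M_m$, indexed by $\{0,\dots,d'\}$, such that
\begin{gather}
Me_0=(1,x),\qquad 0\preceq M_i\preceq M,\qquad \Tr M\le\Xi,\label{eq:sdp1}\\
\sum_i(M-M_i)\preceq(k+\delta m)M+k\zeta I,\qquad \sum_iE_iM_iE_i^\top\preceq(mt+k\zeta)I.\label{eq:sdp2}
\end{gather}
\end{definition}

The intended solution has $M=(1,x)(1,x)^\top$, with $M_i=M$ for inliers and $M_i=0$ for outliers. The set $\cQ_k(y,t)$ is compact and convex.

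\begin{lemma}[Sensitivity]\label{lem:sens}
If $y$ and $y'$ differ in at most one point, then $\cQ_k(y,t)\subseteq\cQ_{k+1}(y',t)$.
\end{lemma}
\begin{proof}
Set $M_i=0$ at the changed index. The first sum in \eqref{eq:sdp2} grows by at most $M$, and the second does not grow.
\end{proof}

\begin{lemma}[Accuracy]\label{lem:sdp}
Suppose that $|x^*|\le R$ and that there are weights $\omega\in[0,1]^m$ with
\[
\sum_i(1-\omega_i)\le\delta m,\qquad\sum_i\omega_i(y_i-x^*)(y_i-x^*)^\top\preceq mtI.
\]
Then $x^*\in\cQ_0(y,t)$. If $k\le(1-3\delta)m$, then every $x\in\cQ_k(y,t)$ satisfies $|x-x^*|^2\le5t/\delta$.
\end{lemma}
\begin{proof}
For the first claim take $M=(1,x^*)(1,x^*)^\top$ and $M_i=\omega_iM$.

For the second, fix a unit vector $v$ and put $z=(\ip{v,x^*},-v)$. Then $|z|^2\le1+R^2$, and $z=E_i^\top v-\ip{v,y_i-x^*}e_0$ for each $i$. Since $M_i\succeq0$ and $(M_i)_{00}\le1$,
\[
\sum_i\omega_iz^\top M_iz\le2\sum_iv^\top E_iM_iE_i^\top v+2\sum_i\omega_i\ip{v,y_i-x^*}^2\le4mt+2m\zeta.
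\]
On the other hand,
\[
\sum_i\omega_iM_i=mM-\sum_i(M-M_i)-\sum_i(1-\omega_i)M_i\succeq\delta mM-m\zeta I.
\]
Thus $\delta z^\top Mz\le4t+\zeta(3+R^2)\le5t$. By Cauchy--Schwarz and $M_{00}=1$, we have $z^\top Mz\ge(z^\top Me_0)^2=\ip{v,x^*-x}^2$.
\end{proof}

The weights exist as soon as first moments are bounded. Put $\tau=6/\delta$.

\begin{lemma}[Weights]\label{lem:weights}
There is a constant $\Gamma=\Gamma(\delta)\ge128/\delta^2$ with the following property. Let $z_1,\dots,z_m$ be i.i.d.\ in $\R^{d'}$, with $d'\le m/\Gamma$ and $\E|\ip{v,z_i}|\le|v|$ for all $v$. With probability at least $1-e^{-m/\Gamma}$,
\begin{equation}\label{eq:count}
\#\{i:|\ip{v,z_i}|>\tau|v|\}\le\delta m/3\qquad\text{for all }v.
\end{equation}
On this event there is $\omega\in[0,1]^m$ with $\sum_i(1-\omega_i)\le\delta m$ and $\sum_i\omega_iz_iz_i^\top\preceq16\tau^2mI$.
\end{lemma}
\begin{proof}
The set $\{z:|\ip{v,z}|>\tau|v|\}$ is a union of two halfspaces, and it has probability at most $1/\tau=\delta/6$. So \eqref{eq:count} follows from Fact~\ref{fact:vc} when $\Gamma$ is large.

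Let $W\succeq0$ have trace $1$, and let $g\sim\mathcal N(0,W)$. If $z_i^\top Wz_i>16\tau^2$, then $|\ip{g,z_i}|>2\tau$ with probability at least $0.6$. Also $|g|>2$ with probability at most $1/4$. So $|\ip{g,z_i}|>\tau|g|$ with probability at least $1/3$. Averaging \eqref{eq:count} over $v=g$ shows that there are at most $\delta m$ such indices.

Give these indices weight $0$ and the others weight $1$. Then $\sum_i(1-\omega_i)\le\delta m$ and $\sum_i\omega_iz_i^\top Wz_i\le16\tau^2m$. The last sum is bilinear in $(\omega,W)$, and both variables range over compact convex sets. By the minimax theorem, a single $\omega$ works for all $W$.
\end{proof}

\subsection{Combining All Bucket Sizes}\label{sec:family}

Assume $n\ge\Gamma d$, and fix $k_0$ with $\Gamma\ell\le k_0\le n$. At \emph{scale} $s\ge0$, form $m_s=\lfloor n/2^s\rfloor$ disjoint buckets of $2^s$ consecutive points, with means $Z_{s,1},\dots,Z_{s,m_s}$. Let $S$ be the largest $s$ with $m_s\ge k_0$. For $s\le S$, let $P_s$ be the projection onto the first
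\[
d_s=\min(d,\lfloor m_s/\Gamma\rfloor)\ge1
\]
coordinates. Note that $P_0=I$. With $t_s=64\tau^24^{-s/q}\ge1/n$, define
\begin{equation}\label{eq:family}
\cC_k(X)=\big\{\theta:\ P_s\theta\in\cQ_k\big((P_sZ_{s,i})_i,\,t_s\big)\text{ for all }s\le S\big\}.
\end{equation}
One data point affects at most one bucket at each scale, so this family is stable by Lemma~\ref{lem:sens}.

For $k\le(1-3\delta)n$, let $s(k)$ be the largest $s\le S$ with $k\le(1-3\delta)m_s$. Then $m_{s(k)+1}<\max(k_0,5k/2)$. Also $m_s\ge2m_{s+1}$ for all $s$, and $m_S\ge\Gamma\ell$. These facts give
\begin{equation}\label{eq:scales}
2^{-s(k)}\le\frac{5(k+k_0)}n,\qquad\sum_{s\le S}e^{-m_s/\Gamma}\le\beta.
\end{equation}

\begin{lemma}\label{lem:family}
With probability at least $1-\beta$ over $X\sim\cD^n$, we have $\mu\in\cC_0(X)$, and for all $k\le(1-3\delta)n$, $\theta\in\cC_k(X)$ and $s\le s(k)$,
\[
|P_s(\theta-\mu)|\le C2^{-s/q}.
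\]
In particular, if $k_0\ge\Gamma d$, then $|\theta-\mu|\le C((k+k_0)/n)^{1/q}$.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:vbe}, $\E|\ip{v,Z_{s,i}-\mu}|\le2^{1-s/q}|v|$. At each scale apply Lemma~\ref{lem:weights} to $z_i=2^{s/q-1}P_s(Z_{s,i}-\mu)$, and then Lemma~\ref{lem:sdp} with $x^*=P_s\mu$. The total failure probability is bounded in \eqref{eq:scales}. If $k_0\ge\Gamma d$, then every $P_s$ is the identity, and we take $s=s(k)$.
\end{proof}

\begin{lemma}[Running time]\label{lem:impl}
Let $\nu$ be the law of $c+\Pi y$, where $y$ is uniform in a centered Euclidean ball of $\R^{n'}$ and $d\le n'\le n$. Let $L$ be a positive multiple of $K$ or of $B$, and suppose $\Xi\ge2(1+|c|^2+d)$. For the family \eqref{eq:family}, $\EM(\nu,L,\e)$ has an implementation with precision $\xi$ that runs in time polynomial in the input length, $1/\e$ and $\log(1/\xi)$.
\end{lemma}

The proof is in Appendix~\ref{app}.

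\subsection{Proof of Theorem~\ref{thm:coarse}}

Use the family \eqref{eq:family} with $k_0=\Gamma(d+\ell)$. Put $k_1=(d+\ell)/\e$ and $a=(k_1/n)^{1/q}\le1$. Let $\nu$ be uniform on $2RB$, and run $\EM(\nu,aB,\e)$ with precision $a$. Privacy and running time follow from Lemma~\ref{lem:impl}.

Condition on the event of Lemma~\ref{lem:family}, and let $h\le\eta n$ be the number of corrupted points. Then $\mu\in\cC_h(Y)$ and $\mu+aB\subseteq2RB$. Let $J=C_1k_1+\delta h$ for a constant $C_1\ge1$. The assumption on $n$ gives $J\le\delta n$.

For $J\le j\le\delta n$, every point of score at most $h+2j$ lies in $\cC_{\lfloor2h+2j\rfloor}(X)+aB$. By Lemma~\ref{lem:family}, its distance from $\mu$ is at most $C_2(j/n)^{1/q}\le C_2ua$, where $u=j/k_1$ and $C_2$ does not depend on $C_1$. If $C_1$ is large, \eqref{eq:em} gives
\[
\Pr\big(h+j<\score_Y(\EM)\le h+2j\big)\le e^{-u(d+\ell)/6}(C_2u)^d\le e^{-u\ell/6}.
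\]
The sum of these bounds over $j=J,2J,4J,\dots$ is at most $\beta/8$. For the remaining scores, \eqref{eq:em} and the assumption on $n$ give
\[
\Pr\big(\score_Y(\EM)>h+\delta n\big)\le e^{-\e\delta n/6}(2Rn/k_1)^d\le\beta/8.
\]
By \eqref{eq:impl}, the output is within $C_2(J/n)^{1/q}+a$ of $\mu$, except with probability $\beta/2+e^{-n}\le\beta$. Replacing $\beta$ by $\beta/2$ accounts for the conditioning. \qed

\section{Fine Estimation}

From now on $p=2$. The following theorem implies Theorem~\ref{thm:main}, because $\alpha\le1$.

\begin{theorem}\label{thm:fine}
Let $n\ge C(d\log(2R)+\ell)/\e$. There is an $\e$-DP algorithm which, given an $\eta$-corruption of $n$ samples from $\cD$, outputs $\hat\mu$ such that with probability at least $1-\beta$,
\[
\|\hat\mu-\mu\|\le C\left(\sqrt{\frac{w^2\Lambda^3+\ell}{\e n}}+\sqrt{\frac\Delta n}+\sqrt\eta\right).
\]
One may take
\begin{enumerate}
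\item[(a)] $\Delta=d$, in polynomial time;
\item[(b)] $\Delta=\Lambda^2\Tr Q$, in polynomial time, given $Q\succeq0$ with $\|x\|^2\le x^\top Qx$ for all $x$;
\item[(c)] $\Delta=0$, with no bound on the running time.
\end{enumerate}
\end{theorem}

Each case needs a stable family for which the sample is good. Lemma~\ref{lem:family} supplies one for (a). We treat (b) and (c) next.

\subsection{Norms Dominated by a Quadratic Form}

After a rotation we may assume that $Q=\operatorname{diag}(\lambda_1,\dots,\lambda_d)$ with $\lambda_1\ge\dots\ge\lambda_d$.

\begin{lemma}\label{lem:trace}
Use the family \eqref{eq:family} with $k_0=\Gamma\ell$. With probability at least $1-\beta$, the sample is $(C,k_0,C\sqrt{\Tr Q/n})$-good for $\mu$.
\end{lemma}
\begin{proof}
Work on the event of Lemma~\ref{lem:family}. For $\theta\in\cC_k(X)$, write $x=\theta-\mu$ as
\[
x=P_{s(k)}x+\sum_{s=1}^{s(k)}(P_{s-1}-P_s)x.
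\]
By \eqref{eq:scales}, the first term has Euclidean length at most $C\sqrt{(k+k_0)/n}$.

The terms of the sum have disjoint supports, and term $s$ vanishes unless $d_s<d$. When $d_s<d$, term $s$ is supported on coordinates after $d_s$ and has squared length at most $C2^{-s}\le Cd_s/n$. Hence
\[
\|x-P_{s(k)}x\|^2\le\frac Cn\sum_{s\le S:\,d_s<d}d_s\lambda_{d_s}.
\]
The intervals $(d_s/2,d_s]$ that occur in this sum are disjoint, and each contains at least $d_s/2$ integers. So the sum is at most $2\Tr Q$.
\end{proof}

\subsection{Arbitrary Norms in Unbounded Time}

Keep the buckets of Section~\ref{sec:family}, with $k_0=\Gamma\ell$. Let $j_s=\lfloor\log_2(\delta^2n/32)\rfloor-s$. For $s\le S$,
\begin{equation}\label{eq:js}
2\le\delta^2n2^{-s}/64\le2^{j_s}\le\delta^2m_s/16.
\end{equation}
Take the sets $\cT_j$ from Fact~\ref{fact:chain}. Put $\mathcal U_0=\R^d$, and put $\mathcal U_s=\cT_{j_s}\cup(\cT_{j_s}-\cT_{j_s-1})$ for $1\le s\le S$. Define $\cC'_k(X)$ to be the set of $\theta$ such that
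\[
\#\{i:|\ip{u,Z_{s,i}-\theta}|>\tau2^{-s/2}|u|\}\le k+\delta m_s\qquad\text{for all }s\le S\text{ and }u\in\mathcal U_s.
\]
One data point changes each count by at most $1$, so this family is stable.

\begin{lemma}\label{lem:chain}
For the family $\cC'$, with probability at least $1-\beta$ the sample is $(C,k_0,Cw/\sqrt n)$-good for $\mu$.
\end{lemma}
\begin{proof}
We first show that $\mu\in\cC'_0(X)$. At scale $0$ this follows from \eqref{eq:count}, except with probability $e^{-m_0/\Gamma}$. Let $s\ge1$ and fix $u$. By Chebyshev's inequality each bucket is counted with probability at most $\tau^{-2}\le\delta/2$. By Hoeffding's inequality the count exceeds $\delta m_s$ with probability at most $e^{-\delta^2m_s/2}$. Since $|\mathcal U_s|\le2^{2^{j_s+1}}\le e^{\delta^2m_s/8}$, scale $s$ fails with probability at most $e^{-m_s/\Gamma}$. By \eqref{eq:scales}, the total failure probability is at most $\beta$.

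Now let $\theta\in\cC'_k(X)$, $x=\theta-\mu$ and $s^*=s(k)$. For $s\le s^*$ and $u\in\mathcal U_s$, at most $k+2\delta m_s<m_s$ buckets are counted for $\theta$ or for $\mu$. Any other bucket shows that
\[
|\ip{u,x}|\le2\tau2^{-s/2}|u|.
\]
Given $v\in K^\circ$, put $v_0=v$ and $v_s=\pi_{j_s}v$ for $1\le s\le s^*$. Then $v=v_{s^*}+\sum_{s<s^*}(v_s-v_{s+1})$, where $v_{s^*}\in\mathcal U_{s^*}$ and $v_s-v_{s+1}\in\mathcal U_s$. Therefore
\[
\ip{v,x}\le2\tau2^{-s^*/2}|v|+C\sum_{s=1}^{s^*}2^{-s/2}|v-v_s|\le C\sqrt{\frac{k+k_0}n}\,|v|+\frac{Cw}{\sqrt n}.
\]
The last step uses \eqref{eq:scales}, \eqref{eq:js} and Fact~\ref{fact:chain}. For $v$ on the boundary of $K^\circ$, the right side is the support function of $C\sqrt{(k+k_0)/n}\,B+(Cw/\sqrt n)K$. So $x$ belongs to this set.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fine}}

Run Theorem~\ref{thm:coarse} with budget $\e/2$ to get $c_0$. Then run Theorem~\ref{thm:meta} on the same data, with budget $\e/2$ and
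\[
T=\Big\lceil\log_2\Big(1+\frac d{w^2+\ell}\Big)\Big\rceil\le C\Lambda.
\]
In case (a), use the family \eqref{eq:family} with $k_0=\Gamma(d+\ell)$ and $\rho=0$, as Lemma~\ref{lem:family} allows. In cases (b) and (c), use Lemmas~\ref{lem:trace} and~\ref{lem:chain}. Take the constant $A$ large enough that Theorem~\ref{thm:coarse} gives $|c_0-\mu|\le A$.

The sample size condition of Theorem~\ref{thm:meta} holds, because $T\ell\le\ell+2d$ and $T^2\le Cd$. That theorem applies to each fixed $X$, $Y$ and $c_0$, so it does not matter that $c_0$ depends on the data. Since $4^{-T}(d+\ell)\le w^2+\ell$,
\[
2^{-T}|c_0-\mu|\le C\sqrt{(w^2+\ell)/(\e n)}+C\sqrt\eta.
\]
Substituting $k_0$ and $\rho$ gives the stated error. In case (c), the term $T\rho\le C\Lambda w/\sqrt n$ is absorbed by the first term. The failure probability is at most $3\beta$, and we rescale $\beta$. Privacy follows by composition. In cases (a) and (b), Lemma~\ref{lem:impl} bounds the running time. \qed

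\subsection{Consequences}

\begin{corollary}[Bounded empirical covariance]\label{cor:emp}
Let $n\ge C(d\log(2R)+\ell)/\e$. There is a polynomial-time $\e$-DP algorithm such that, for every dataset with empirical mean $\bar X\in RB$ and empirical covariance at most $I$, with probability at least $1-\beta$,
\[
\|\hat\mu-\bar X\|\le C\sqrt{(w^2\Lambda^3+\ell)/(\e n)}.
\]
\end{corollary}
\begin{proof}
Let $b=6n$, and draw $bn$ indices uniformly and independently. If some index appears more than $2b$ times, output $0$. This event does not depend on the data and has probability at most $ne^{-b/3}\le\beta/2$. Otherwise run Theorem~\ref{thm:fine}(a) on the selected points, with privacy $\e/(2b)$ and failure probability $\beta/2$. The result is $\e$-DP by group privacy. The selected points are i.i.d.\ from the empirical distribution, and the term $\sqrt{d/(bn)}\le1/\sqrt n$ is absorbed.
\end{proof}

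\begin{corollary}[Every coordinate]\label{cor:linf}
Error $\alpha+O(\sqrt\eta)$ in $\ell_\infty$ is attainable in polynomial time, under $\e$-DP and with probability $1-\beta$, from
\[
O\left(\frac{1/\e+\sqrt{d/\e}}{\alpha^2}\big(\log^4(2d)+\ell\big)+\frac{d\log(2R)}\e\right)\quad\text{samples.}
\]
\end{corollary}
\begin{proof}
Split the coordinates into $g=\lceil\sqrt{\e d}\,\rceil$ groups of size at most $\lceil d/g\rceil$. Apply Theorem~\ref{thm:main} to each group, with privacy $\e/g$ and failure probability $\beta/g$.
\end{proof}

Finally, suppose that the covariance is at most a known $\Sigma\succ0$ with top eigenvalue $\lambda_1$, and that $|\Sigma^{-1/2}\mu|\le R$. Apply case (b) to the data $\Sigma^{-1/2}X_i$, with $Q=\Sigma/\lambda_1$ and $\|x\|^2=x^\top Qx$. In polynomial time this gives Euclidean error
\[
O\Big(\sqrt{\big(\Tr\Sigma\cdot\log^3(2d)+\lambda_1\ell\big)/(\e n)}+\sqrt{\lambda_1\eta}\Big).
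\]
In this special case a similar bound, up to logarithms, also follows by applying a Euclidean estimator to dyadic blocks of eigenvectors.

\section{Lower Bounds}

\subsection{The Cost of Privacy}

We use the packing method with the two-point distributions of Barber and Duchi \cite{BD14}, as \cite{HKM22} does. Let $\kappa=\min_{|x|=1}\|x\|$.

\begin{theorem}\label{thm:lb}
Let $\alpha\le1/8$, $\beta\le1/4$ and $R\ge4\max(1,\alpha^2/\kappa^2)$. Suppose that an $\e$-DP algorithm achieves $\|\hat\mu-\mu\|\le\alpha$ with probability $1-\beta$, on uncorrupted samples from every distribution with $|\mu|\le R$ and covariance at most $I$. Then
\[
n=\Omega\left(\frac{w^2/\Lambda^2+\log(1/\beta)}{\alpha^2\e}+\frac{d\log R}\e\right).
\]
For the Euclidean norm and the class \eqref{eq:moment}, the first term may be replaced by $\Omega_p((d+\log(1/\beta))/(\alpha^q\e))$.
\end{theorem}

\begin{proof}
Consider $N\ge2$ distributions in the class, one of them the point mass at $0$. Suppose that their means are more than $2\alpha$ apart and that each puts mass at least $1-\gamma$ on $0$. A sample from any of them has at most $4\gamma n$ nonzero points with probability at least $3/4$. By group privacy, the output on the all-zero dataset is within $\alpha$ of each mean with probability at least $\frac12e^{-4\e\gamma n}$. For the $N-1$ nonzero means these events are disjoint failures. Hence
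\begin{equation}\label{eq:pack}
4\e\gamma n\ge\log\frac{N-1}{2\beta}\ge\max\Big(\log N,\ \tfrac12\log\tfrac1\beta\Big).
\end{equation}

First take point masses on a maximal subset of $RB$ that contains $0$ and has Euclidean distances greater than $\sqrt R\ge2\alpha/\kappa$. It has at least $R^{d/2}$ points. So \eqref{eq:pack} with $\gamma=1$ gives $n\ge d\log R/(8\e)$.

Next let $t\ge4\alpha$ and $\gamma=(4\alpha/t)^q$. Take a maximal subset of $B$ that contains $0$ and has $\|\cdot\|$-distances greater than $t$. It has at least $N(B,tK)$ points. To each point $v$ attach the distribution with mass $\gamma$ at $\gamma^{-1/p}v/2$ and the remaining mass at $0$. This distribution satisfies \eqref{eq:moment} and has mean $2\alpha v/t$, so \eqref{eq:pack} applies. At $t=1/2$ there are at least two points, and at least $2^d$ in the Euclidean case. This proves the $\log(1/\beta)$ term and the last sentence of the theorem. For $p=2$ we also get
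\[
\log N(B,tK)\le64\,\e n\alpha^2/t^2\qquad\text{for all }t\ge4\alpha.
\]

We pass to the dual ball by an argument of Tomczak-Jaegermann \cite[Section 3.3]{LT91}. Cover $K^\circ$ by Euclidean balls of radius $2t$, and cover each of those by translates of $(t^2/4)K$. Two points $x,y\in K^\circ$ in one translate satisfy $|x-y|^2\le2\|x-y\|\le t^2$. Thus
\[
N(K^\circ,tB)\le N(K^\circ,2tB)\,N(B,(t/8)K).
\]
Iterating gives $\log N(K^\circ,tB)=O(\e n\alpha^2/t^2)$ for $t\ge32\alpha$.

Let $t_0=w/(2C_D\sqrt d)$. If $t_0\ge32\alpha$, Fact~\ref{fact:chain} gives $w=O(\alpha\sqrt{\e n}\,\Lambda)$, as required. Otherwise $w^2/\alpha^2=O(d)$, and the claim follows from $n\ge d\log R/(8\e)$.
\end{proof}

\subsection{The Cost of Efficiency}

Now the algorithm learns about the norm only from an evaluation oracle and an upper bound $W$ on the width. It need not be private, and its other computation is unrestricted.

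\begin{theorem}\label{thm:oracle}
For every $C_1\ge1$ there is $c>0$ with the following property. Let $1/c\le W\le\sqrt d/10$ and $d\le n\le cd/\alpha^2$. There is $\eta\le10^{-3}$ such that every algorithm making at most $e^{cW^2}$ evaluations has
\[
\|\hat\mu-\mu\|>\alpha+C_1\sqrt\eta
\]
with probability at least $0.9$ on some instance. The instance consists of a norm with width in $[W/3,W]$, a distribution with $|\mu|\le1$ and covariance at most $I$, and an $\eta$-corruption of its samples.
\end{theorem}

So the last term of \eqref{eq:main} is necessary for polynomial-time oracle algorithms when $w^2$ grows faster than $\log n$. In the proof the norm hides one direction, and the corruptions cancel the evidence for that direction in the data.

\begin{proof}
Put $b=(1000C_1)^2$, $\gamma=d/(bn)$, $\eta=100d/(b^2n)$ and $\kappa=W/(2\sqrt d)\le1/20$. Define $\varrho$ by
\begin{equation}\label{eq:cancel}
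b\varrho=(1-\varrho)(1-e^{-1/b}),
\end{equation}
so that $\varrho\le b^{-2}$.

\emph{The instance.} Draw uniform signs $z\in\{\pm1\}^d$. Independently, call each coordinate \emph{heavy} with probability $\varrho$. Let $u_j=bz_j$ if $j$ is heavy, and $u_j=z_j$ otherwise. Then $|u|^2\ge d$ and $\E|u|^2\le2d$, so $|u|\le10\sqrt d$ except with probability $0.02$. The norm is
\[
\|x\|=\max\big(|\ip{u,x}|/|u|,\ \kappa|x|\big).
\]
It is correctly scaled, and its width lies between $\kappa\E|G|\ge W/3$ and $1+W/2\le W$.

A sample equals $\sqrt{d/\gamma}\,z_je_j$ with probability $\gamma/d$ for each $j$, and equals $0$ otherwise. Its second moment matrix is $I$, and its mean is $\mu=\sqrt{\gamma/d}\,z$. Thus $|\mu|=\sqrt\gamma$, and $\|\mu\|\ge\sqrt\gamma/10$ when $|u|\le10\sqrt d$.

The number of nonzero samples is binomial. It is within total variation distance $\gamma\le10^{-6}$ of a Poisson variable with mean $d/b$ \cite{BH84}. At this cost we may assume that the numbers of samples on the $d$ axes are independent Poisson variables with mean $1/b$.

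\emph{The adversary.} On each heavy axis $j$, the adversary replaces all samples by $0$. It then replaces $N_j$ zeros by $-\sqrt{d/\gamma}\,z_je_j$, where $N_j$ is a Poisson variable of mean $1/b$ conditioned to be positive. As $\E N_j\le2$, the expected number of changes is at most $3d/b^2$. So the budget $\eta n$ is exceeded with probability at most $0.03$. The zeros run out with probability at most $2/b$. In either case the adversary does nothing, and we count these events as failures of the argument.

Apply one uniformly random permutation to both the clean and the corrupted data. Then the algorithm's input is a randomized function of the signed counts $o_1,\dots,o_d\in\mathbb Z$ of points on the axes.

\emph{The hidden direction stays hidden.} The pairs $(u_j,o_j)$ are independent. We claim that $\E[u_j\mid o_j]=0$. For $o_j=0$ this holds by symmetry. Let $f$ be the Poisson mass function with mean $1/b$. For $i\ge1$, \eqref{eq:cancel} gives
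\[
\E[u_j\mathbf 1\{o_j=i\}]=\frac{1-\varrho}2f(i)-b\cdot\frac\varrho2\cdot\frac{f(i)}{1-e^{-1/b}}=0.
\]
Negative values of $o_j$ are symmetric.

Run the algorithm and answer each query $x$ by $\kappa|x|$. Its queries and its output then depend only on $o$ and on independent randomness. For each such vector $x$, Hoeffding's inequality conditional on $o$ and that randomness gives
\[
\Pr\big(|\ip{u,x}|>\kappa\sqrt d\,|x|\big)\le2e^{-W^2/(8b^2)}.
\]
If $c$ is small, then except with probability $0.01$ all queries and the output satisfy $\|x\|=\kappa|x|$. On this event the run agrees with a run that uses the true oracle. Moreover,
\[
\|\hat\mu\|=\kappa|\hat\mu|\le\kappa|\hat\mu-\mu|+\kappa|\mu|\le\|\hat\mu-\mu\|+\sqrt\gamma/20.
\]
Together with $\sqrt\gamma/10\le\|\mu\|\le\|\hat\mu-\mu\|+\|\hat\mu\|$, this gives $\|\hat\mu-\mu\|\ge\sqrt\gamma/40$.

On the other hand $C_1\sqrt\eta=\sqrt\gamma/100$, and $\alpha\le\sqrt{cb\gamma}\le\sqrt\gamma/100$ for small $c$. The excluded events have total probability less than $0.1$. So some fixed $u$ has the stated property.
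\end{proof}

The obstruction persists without corruptions if one asks for privacy and high confidence. By group privacy, an $\e$-DP algorithm that fails with probability $\frac12e^{-\e\eta n}$ on clean data fails with probability at most $1/2$ under $\eta$-corruption, as observed in \cite{GH22}.

\appendix
\section{Deferred Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:impl}]
Let $\lambda=\e/6$, and let $\mathbb B\subset\R^{n'}$ be the ball that defines $\nu$. Put
\[
F_k=\{y\in\mathbb B:\score_Y(c+\Pi y)\le k\},
\]
so that $F_n=\mathbb B$. As in \cite{HKMN23}, we sample from a mixture of the uniform distributions on these sets.

\emph{Oracles for the level sets.} Consider tuples made of $y\in\mathbb B$, a point $\theta$ with $c+\Pi y-\theta\in L$, and, for each scale $s$, matrices satisfying \eqref{eq:sdp1} with $x=P_s\theta$. In the coordinates given by $y$, $\theta$ and the free matrix entries, these tuples form a convex body $\Omega$ with a weak membership oracle. It lies in a ball of radius $2^{\mathrm{poly}}$. It contains a ball of radius $2^{-\mathrm{poly}}$ around the point
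\[
y=0,\qquad\theta=c,\qquad M=(1,P_sc)(1,P_sc)^\top+\operatorname{diag}(0,I),\qquad M_i=M/2.
\]
Let $V_k$ be the largest eigenvalue, over all scales, of the matrices
\[
\sum_i(M-M_i)-(k+\delta m_s)M\qquad\text{and}\qquad\sum_iE_iM_iE_i^\top-m_st_sI.
\]
The function $V_k$ is convex, $2^{\mathrm{poly}}$-Lipschitz and efficiently computable, and $V_{k+1}\le V_k$ on $\Omega$. For $k<n$, the set $F_k$ is the projection of $\Omega\cap\{V_k\le k\zeta\}$ onto $y$.

Minimize each $V_k$, $k<n$, over $\Omega$ to within $\zeta/8$. Let $k^*$ be the first $k$ whose computed minimum is at most $(k-\frac12)\zeta$, or $n$ if there is none. If $F_k$ is nonempty, then $k^*\le k+1$. So $\score^*=\max(\score_Y,k^*)$ exceeds $\score_Y$ by at most $1$ on the support of $\nu$. Using $\score^*$ in its place changes all probabilities by a factor within $e^{\pm\lambda}$.

For $k^*\le k<n$, move the point found at level $k^*$ slightly toward the interior point above. This gives an explicit ball of radius $2^{-\mathrm{poly}}$ inside $\Omega\cap\{V_k\le k\zeta\}$. By Fact~\ref{fact:convex} we can optimize linear functions over this body, hence over its projection $F_k$. So $F_k$ has a known inner ball and a weak membership oracle.

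\emph{Sampling.} We have $e^{-\lambda\score^*}=\sum_{k=k^*}^ng_k\mathbf 1_{F_k}$, where $g_k=e^{-\lambda k}-e^{-\lambda(k+1)}$ for $k<n$ and $g_n=e^{-\lambda n}$. Let $\cG$ be a finite grid with cells of diameter at most $\xi$, covering a cube around the support of $\nu$. It does not depend on $Y$, and we may take $|\cG|$ to be a power of two.

Estimate each $g_k\vol(F_k)$ to within $e^{\pm\lambda/2}$. Choose $k$ with probability proportional to its estimate, draw $y$ from $F_k$, and round $c+\Pi y$ to $\cG$. If a subroutine fails, return a fixed grid point. Let $\tilde\pi_Y$ be the resulting law, and let $\pi_Y$ be the law of the rounded output of $\EM$. By Fact~\ref{fact:convex}, in time polynomial in $\log(1/\delta')$ we can ensure that
\[
e^{-2\lambda}\pi_Y(z)-\delta'\le\tilde\pi_Y(z)\le e^{2\lambda}\pi_Y(z)+\delta'\qquad\text{for all }z\in\cG.
\]

\emph{Exact privacy.} With probability $u=2^{-2n-1}$, output a uniform point of $\cG$ instead. Take $\delta'=\lambda u/|\cG|$. Since $\lambda\le1-e^{-2\lambda}\le e^{2\lambda}-1$, the final law is pointwise within $e^{\pm2\lambda}$ of $(1-u)\pi_Y+u/|\cG|$. This last law is $2\lambda$-DP, so the algorithm is $6\lambda=\e$-DP. The same comparison gives \eqref{eq:impl}, because $e^{2\lambda}\le2$ and $2u\le e^{-n}$.
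\end{proof}

It remains to choose $\Xi$. Every output of the implementation lies in its grid. Hence every center $c_t$ used by our algorithms has length at most a fixed polynomial in $n$ and $R$, whatever the data. So a single $\Xi=\mathrm{poly}(n,R)$, chosen in advance, meets the hypothesis of Lemma~\ref{lem:impl} in every call.

\end{document}
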